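\documentclass[12pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{{\upshape(\theenumi)}}

\newcommand{\Cs}{$C^*$-algebra}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\N}{\mathbb N}

\begin{document}

\title{The finite/infinite dichotomy for crossed products\\ over a free finite-dimensional system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let a countable exact group $G$ act minimally on a compact space $X$ of arbitrary dimension, and suppose that the action has a free factor of finite covering dimension. We show that $C(X)\rtimes_r G$ is stably finite if $X$ carries an invariant probability measure, and purely infinite if it does not. Such an algebra therefore never contains both an infinite and a non-zero finite projection. Neither the action nor the factor needs to be amenable, and the factor may preserve a measure.

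If the action is amenable and the group is not, then the action also has dynamical comparison. For arbitrary free, minimal, amenable actions of non-amenable groups we show that comparison is equivalent to a smallness condition on boundaries.
\end{abstract}

\section{Introduction}

Murray and von Neumann built their first examples of factors from free ergodic group actions, and the type of such a factor is determined by the invariant measures. Cuntz asked whether the non-zero projections of a simple \Cs{} must likewise be all finite or all infinite. R\o rdam \cite{Ror} showed that they need not be, even in a nuclear crossed product $D\rtimes\mathbb Z$. His coefficient algebra $D$ is non-commutative, and finiteness is protected by Euler classes over an infinite product of spheres. Keuppens and Mart\'inez \cite{KM} have since described this example by a minimal amenable \'etale groupoid with an infinite-dimensional unit space.

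It remains to ask whether the phenomenon can occur in the setting of the original examples, that is, in $C(X)\rtimes_rG$ for a free minimal action on a compact space. An invariant probability measure makes this algebra stably finite. The question is whether it is purely infinite when there is no such measure. This was studied by R\o rdam and Sierakowski \cite{RS}. For amenable actions it belongs, together with its dynamical counterpart, to Problems XXXII(2) and XXXIII of Schafhauser, Tikuisis and White \cite{STW}.

The closest earlier results are of two kinds. Those of the first kind restrict the group: Gardella, Geffen, Kranz and Naryshkin \cite{GGKN} treat amenable actions of groups with paradoxical towers, on arbitrary compact metrizable spaces. Those of the second kind restrict the space. Elek and Tim\'ar \cite{ET} treat free amenable actions on the Cantor set, and Liu, Ma and Wu \cite{LMW} treat all minimal amenable actions on zero-dimensional compact metrizable spaces; see Glasner and Liu \cite{GL} for amenable groups. Without amenability, dynamical comparison can fail for topologically free Cantor actions, as Boldrini and Prasad \cite{BP} have shown.

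We prove here (Theorem~\ref{thm:dichotomy}) that \emph{the dichotomy holds for every minimal action of every countable exact group, on a space of any dimension, provided that the action has a free finite-dimensional factor.} When the action is amenable and there is no invariant measure, we also obtain dynamical comparison. Nothing is assumed about the fibres over the factor. The factor may be an odometer or a rotation action on a compact Lie group. In that case it has an invariant measure, and all paradoxical behaviour takes place in fibres that may be infinite-dimensional and connected.

This is not a full solution of the problems in \cite{STW}, since we do not know how to dispense with the factor altogether. The proof uses only a weaker condition, that certain boundaries are thin. For free amenable actions of non-amenable groups this condition is also necessary for comparison (Corollary~\ref{cor:criterion}).

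The argument keeps three hypotheses apart. The absence of invariant measures gives a paradoxical decomposition in which the pieces overlap at most $k$ times (Section~2). Freeness of the factor is used to send many long random arrows out of every point, so that the overlaps form no short circuits outside a set of small measure (Section~4). Exactness converts the absence of short circuits into a lower bound for an operator (Section~3). The random arrows are chosen on the factor, before it is known where the overlaps are. This is why the dimension of $X$ does not enter.

Several ingredients have well-known ancestors. Trees were played against amenability by Adams \cite{Adams}, and graphs of large girth against property~A by Willett \cite{Wil}. Random forests in the orbits of a non-amenable group go back to Gaboriau and Lyons \cite{GaL}, and Kun \cite{Kun} used expansion to rule out short cycles in random subgraphs. Lemma~\ref{lm:derandom} is the method of conditional expectations \cite{ES}, which Bernshteyn \cite{Ber} adapted to free zero-dimensional systems. Lemma~\ref{lm:thin} is a greedy argument in the style of Naryshkin \cite{Nar}. The results of \cite{GGKN,ET,LMW,GL} are not used.

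\section{Comparison of compact and open sets}

Throughout, $G$ is a countably infinite discrete group with unit $e$, and $G$-spaces are non-empty, compact and Hausdorff. An \emph{invariant measure} means an invariant Radon probability measure. For a $G$-space $X$ put $A=C(X)\rtimes_rG$, with unitaries $u_g$ satisfying $u_gfu_g^*=f\circ g^{-1}$. The representations $\pi_x$ on $\ell^2(G)$, given for $x\in X$ by
\[
\pi_x(f)\delta_h=f(hx)\delta_h,\qquad \pi_x(u_g)\delta_h=\delta_{gh},
\]
form a faithful family. Supports of functions are always closed supports.

Let $K\subseteq X$ be compact and let $V\subseteq X$ be open. Following \cite{Kerr}, write $K\prec V$ if $K$ is covered by finitely many open sets $U_i$ that have pairwise disjoint translates $g_iU_i\subseteq V$. A minimal action without invariant measures has \emph{dynamical comparison} if $X\prec V$ for every non-empty open set $V$.

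Write $K\precsim V$ if there are $a,f\in C(X)_+$ such that $a>0$ on $K$, $f=0$ outside $V$, and $a\precsim f$ in $A$ in the sense of Cuntz.

\begin{lemma}\label{lm:basic}
If $K\prec V$, then $K\precsim V$, and $\overline O\prec V$ for some open set $O\supseteq K$. Moreover, the following two statements hold for $\prec$, and also with $\precsim$ in place of $\prec$.
\begin{enumerate}
\item If $K_1\prec V_1$, $K_2\prec V_2$ and $V_1\cap V_2=\emptyset$, then $K_1\cup K_2\prec V_1\cup V_2$.
\item If $K\prec O$ and $\overline O\prec V$, then $K\prec V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_i,g_i$ witness $K\prec V$. Choose $\varphi_i\geq0$ supported in $U_i$ with $\sum\varphi_i>0$ on $K$. Then $\sum\varphi_i\precsim\bigoplus\varphi_i\sim\sum\varphi_i\circ g_i^{-1}$, so $K\precsim V$. For $O$ take any open neighbourhood of $K$ whose closure lies in $\bigcup U_i$.

For $\prec$, statement (i) follows by taking the union of the two covers, and (ii) by composing them. For $\precsim$, statement (i) follows from $a_1+a_2\precsim a_1\oplus a_2\precsim f_1\oplus f_2\sim f_1+f_2$. In (ii), a positive function that vanishes outside $O$ is dominated by a multiple of any positive function that is strictly positive on $\overline O$.
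\end{proof}

The next lemma is standard; compare \cite{RS}.

\begin{lemma}\label{lm:pi}
If the action is topologically free and $X\precsim V$ for every non-empty open set $V$, then $A$ is simple and purely infinite.
\end{lemma}

\begin{proof}
The hypothesis gives $1\precsim f$ for every non-zero $f\in C(X)_+$. As $A\neq\mathbb C$, it suffices to show that every non-zero $b\in A_+$ Cuntz dominates such an $f$.

Let $E\colon A\to C(X)$ be the canonical faithful expectation, and assume that $\|E(b)\|=1$. Choose a finite sum $b_0=\sum_{g\in F}f_gu_g$ with $\|b-b_0\|<1/4$. The set $\{E(b)>3/4\}$ contains a non-empty open set $U$ with $gU\cap U=\emptyset$ for $g\in F\setminus\{e\}$. Let $\varphi\geq0$ be supported in $U$ and have norm one. Then $\varphi b_0\varphi=\varphi E(b_0)\varphi$, whence $\|\varphi b\varphi-\varphi E(b)\varphi\|<1/2$. The function $f=(\varphi E(b)\varphi-1/2)_+$ is non-zero, and $f\precsim b$.
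\end{proof}

\begin{lemma}\label{lm:transport}
Let $f\in C(X)_+$ and $\eta>0$. Suppose that $\mu(f)<\eta$ for all invariant measures $\mu$ (there may be none). Then there are functions $f_g\in C(X)_+$, only finitely many of them non-zero, such that
\[
\sum_gf_g=f,\qquad \sum_gf_g\circ g^{-1}<\eta .
\]
\end{lemma}

\begin{proof}
For $a\in C(X)_+$ let $\mathcal C(a)$ be the convex set of all functions $\sum a_g\circ g^{-1}$, where $a=\sum a_g$ is a finite decomposition in $C(X)_+$. If the conclusion fails, the Hahn--Banach theorem gives a state $\kappa$ on $C(X)$ with $\kappa\geq\eta$ on $\mathcal C(f)$. Put $\mu(a)=\inf\kappa(\mathcal C(a))$.

A decomposition of $a+a'$ can be split proportionally into decompositions of $a$ and of $a'$, so $\mathcal C(a+a')=\mathcal C(a)+\mathcal C(a')$. Also $\mathcal C(a\circ g)=\mathcal C(a)$. Hence $\mu$ extends to an invariant positive functional, with $\mu(1)\leq1$ and $\mu(f)\geq\eta$. Normalizing $\mu$ contradicts the hypothesis.
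\end{proof}

Write $N\cdot X\prec k\cdot V$ if there are a finite set $F\subseteq G$ and open sets $U_{j,l,g}$, for $1\le j\leq N$, $1\le l\leq k$ and $g\in F$, with the following two properties. For each $j$, the sets $U_{j,l,g}$ cover $X$. For each $l$, the sets $gU_{j,l,g}$, indexed by $(j,g)$, are pairwise disjoint subsets of $V$. Such relations can be added and composed.

\begin{lemma}\label{lm:slots}
Suppose that the action is minimal and has no invariant measure. For every non-empty open set $V$ there is $k\in\N$ such that $N\cdot X\prec k\cdot V$ for all $N\in\N$.
\end{lemma}

\begin{proof}
By minimality $1\cdot X\prec k_1\cdot V$ for some $k_1$. It is therefore enough to find $m$ with $2m\cdot X\prec m\cdot X$, since then $2^rm\cdot X\prec m\cdot X\prec mk_1\cdot V$ for all $r$.

Lemma~\ref{lm:transport} gives distinct $g_1,\dots,g_n\in G$ and $p_1,\dots,p_n\in C(X)_+$ with $\sum p_s=1$ and $\sum p_s\circ g_s^{-1}<1/8$. Put $m=8n$, and for $0\le s\le n$ put
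\[
P_s(x)=4m\sum_{t\leq s}p_t(x),\qquad Q_s(y)=\sum_{t\leq s}\big(4m\,p_t(g_t^{-1}y)+4\big).
\]
Then $P_n=4m$ and $Q_n<m$. For $j\leq2m$ set $\theta_{j,s}(x)=Q_{s-1}(g_sx)+2+2j-P_{s-1}(x)$, and for an integer $l$ set
\[
U_{j,l,g_s}=\{x: P_{s-1}(x)-1<2j<P_s(x)+1,\ \ |l-\theta_{j,s}(x)|<1\}.
\]
For each $j$ these sets cover $X$. If $x\in U_{j,l,g_s}$ and $y=g_sx$, then $Q_{s-1}(y)<l<Q_s(y)$. Thus $1\le l\le m$, and the pair $(y,l)$ determines $s$, and hence $x$. It also determines $j$, because the numbers $\theta_{j,s}(x)$ for different $j$ are at least $2$ apart.
\end{proof}

Call a closed set $C\subseteq X$ \emph{thin} if $C\prec V$ for every non-empty open set $V$. Translates and closed subsets of thin sets are thin. If $X$ is infinite and the action is minimal, then $X$ has no isolated points, and finite unions of thin sets are thin by Lemma~\ref{lm:basic}(i).

\section{Sparse systems of arrows}

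An action on $X$ is \emph{amenable} if, for every finite set $E\subseteq G$ and every $\varepsilon>0$, there are a finite set $S\subseteq G$ and a continuous map $x\mapsto m_x$ into the probability measures on $S$ (extended by zero to $G$) such that
\begin{equation}\label{eq:amenable}
\sum_{h\in G}|m_{sx}(sh)-m_x(h)|<\varepsilon,\qquad x\in X,\ s\in E.
\end{equation}
The group $G$ is exact if and only if it acts amenably on some compact space; see \cite[Sections 4.3 and 5.1]{BO}.

\begin{definition}
Let $F\subseteq G$ and $I$ be finite sets. A \emph{system of arrows} with labels in $F$ is a family of functions $w_{i,g}\in C(X)_+$, for $i\in I$ and $g\in F$, such that $\sum_gw_{i,g}\leq1$ for each $i$.

The pairs $(h,i)\in G\times I$ are called \emph{arrows}, and $h$ is the \emph{base} of $(h,i)$. The \emph{target set} of $(h,i)$ at a point $x\in X$ is
\[
\tau_x(h,i)=\{gh: g\in F,\ hx\in\supp w_{i,g}\}.
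\]
Two distinct arrows \emph{collide} at $x$ if their target sets at $x$ intersect.

The system is \emph{$R$-sparse} if, for every $x\in X$, every non-empty set $P\subseteq G$ with $|P|\leq R$ contains an element $h$ such that at most one arrow based at $h$ collides at $x$ with an arrow based in $P$.
\end{definition}

For two given arrows, collision is a closed condition on $x$. We also have $\tau_x(hh_0,i)=\tau_{h_0x}(h,i)h_0$. To a system of arrows we attach the elements
\[
t_i=\sum_{g\in F}u_g\,w_{i,g}^{1/2}\in A,\qquad i\in I.
\]
The vector $\pi_x(t_i)\delta_h$ is supported in $\tau_x(h,i)$, and its squared norm is $\sum_gw_{i,g}(hx)\leq1$.

\begin{lemma}\label{lm:select}
Suppose that the action on $X$ is amenable, and let $F\subseteq G$ be finite. There is $R\in\N$ such that every $R$-sparse system with labels in $F$ admits functions $\alpha_i\in C(X)_+$, $i\in I$, with the following properties. Call $(h,i)$ \emph{good} at $x$ if $\alpha_i(hx)<2/5$. Then:
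\begin{enumerate}
\item at most two arrows with a given base fail to be good at $x$;
\item two arrows that are good at $x$ do not collide at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $S$ and $m$ as in \eqref{eq:amenable} for $E=F^{-1}F$ and $\varepsilon=1/5$. Put $R=|S|$.

For each $z\in X$ there is a set $\beta_z\subseteq S\times I$ that contains at most one arrow with each base, and that meets every pair of arrows in $S\times I$ colliding at $z$. To find it, apply sparseness to $P=S$, put the colliding arrow at the resulting element $h$ into $\beta_z$ if there is one, and continue with $S\setminus\{h\}$. Since collision is a closed condition, the same set $\beta_z$ works at all points near $z$. A partition of unity therefore yields functions $\alpha_{h,i}\in C(X)_+$, for $(h,i)\in S\times I$, such that
\[
\sum_i\alpha_{h,i}\leq1,\qquad \alpha_{h,i}(z)+\alpha_{h',i'}(z)\geq1\quad\text{if $(h,i)$ and $(h',i')$ collide at $z$.}
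\]
Put $\alpha_i(x)=\sum_{h\in S}m_x(h)\,\alpha_{h,i}(h^{-1}x)$. Then $\sum_i\alpha_i\leq1$, which gives (i).

For (ii) we may, after translating, consider two arrows $(e,i)$ and $(s,i')$ that collide at $x$. Then $s\in F^{-1}F$, and $(h,i)$ collides with $(sh,i')$ at $h^{-1}x$ for every $h$. Hence
\[
\alpha_i(x)+\alpha_{i'}(sx)\geq\sum_h\min\{m_x(h),m_{sx}(sh)\}>9/10,
\]
so the two arrows cannot both be good.
\end{proof}

\begin{proposition}\label{prop:sparse}
Suppose that $G$ is exact, let $X$ be any $G$-space, and let $F\subseteq G$ be finite. There is $R\in\N$ with the following property. Let $(w_{i,g})$ be an $R$-sparse system with labels in $F$, let $K$ be compact, let $V$ be open, and let $k\geq1$. Assume that
\[
g\cdot\supp w_{i,g}\subseteq V\ \text{ for all } i,g,\qquad \Big\|\sum_it_it_i^*\Big\|\leq k,\qquad \sum_{i,g}w_{i,g}\geq2k+3\ \text{ on }K.
\]
Then $K\precsim V$. If the action on $X$ is amenable, then $K\prec V$.
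\end{proposition}

\begin{proof}
Suppose first that the action is amenable, and take $R$ and $\alpha_i$ from Lemma~\ref{lm:select}. Put $O_{i,g}=\{w_{i,g}>0\}\cap\{\alpha_i<2/5\}$. At a point of $K$ more than two of the sums $\sum_gw_{i,g}$ are positive, so the open sets $O_{i,g}$ cover $K$ by (i).

Suppose that $x\in O_{i,g}$, $x'\in O_{i',g'}$ and $gx=g'x'$, with $(i,g)\neq(i',g')$. Then $(e,i)$ and $(g'^{-1}g,i')$ are distinct good arrows at $x$ with the common target $g$, contrary to (ii). The sets $gO_{i,g}\subseteq V$ are thus pairwise disjoint, and $K\prec V$.

In general, take an amenable $G$-space $Z$ and apply Lemma~\ref{lm:select} to $X\times Z$. A system on $X$ is regarded as a system on $X\times Z$, with the same target sets. Fix $x\in X$ and any $z\in Z$, and call an arrow good if it is good at $(x,z)$. Choose $\chi\in C(X)_+$ that equals $1$ on $K$ and vanishes where $\sum w_{i,g}<2k+\frac52$. Put $v=\sum_it_i$.

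Let $\xi\in\ell^2(G)$ vanish at all $h$ with $\chi(hx)=0$. For each $i$ write $\xi=\xi_i'+\xi_i''$, where $\xi_i'$ is the restriction of $\xi$ to the set of those $h$ for which $(h,i)$ is good. By (ii), the vectors $\pi_x(t_i)\delta_h$ belonging to good arrows are pairwise orthogonal. Together with (i) this gives
\[
\Big\|\sum_i\pi_x(t_i)\xi_i'\Big\|^2\geq\big(2k+\tfrac12\big)\|\xi\|^2,\qquad
\Big\|\sum_i\pi_x(t_i)\xi_i''\Big\|^2\leq k\sum_i\|\xi_i''\|^2\leq2k\|\xi\|^2 .
\]
Hence $\|\pi_x(v)\xi\|\geq c\|\xi\|$, where $c=(2k+\frac12)^{1/2}-(2k)^{1/2}>0$. As $x$ was arbitrary, $\chi v^*v\chi\geq c^2\chi^2$ in $A$.

Choose $f\in C(X)_+$ that vanishes outside $V$ and equals $1$ on all the sets $g\cdot\supp w_{i,g}$. Then $fv=v$, so $\chi^2\precsim vv^*\precsim f$.
\end{proof}

\section{Free actions on zero-dimensional spaces}

In this section $Y$ is a zero-dimensional $G$-space on which $G$ acts freely. The action need not be minimal or amenable. We use repeatedly that, for every finite set $Q\subseteq G$, there is a finite clopen partition of $Y$ such that the $Q$-translates of each member are pairwise disjoint.

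\begin{lemma}\label{lm:derandom}
Let $\sigma$ be a probability measure on a finite set $\Sigma$, and let $b\colon\Sigma^G\to\mathbb R$ depend on finitely many coordinates. There is a locally constant map $c\colon Y\to\Sigma$ such that
\[
\int_Yb\big((c(hy))_{h\in G}\big)\,d\mu(y)\leq\int_{\Sigma^G}b\,d\sigma^G
\]
for every invariant measure $\mu$ on $Y$.
\end{lemma}

\begin{proof}
Let $b$ depend on the coordinates in the finite set $Q$. Take a clopen partition $Y_1,\dots,Y_n$ of $Y$ such that, for each $y$ and $l$, at most one $h\in Q$ satisfies $hy\in Y_l$. We define $c$ on $Y_1,Y_2,\dots$ in turn.

Let $b_l(y)$ be the expected value of $b$ when each coordinate $h\in Q$ with $hy\in Y_1\cup\dots\cup Y_l$ is set equal to $c(hy)$, and the other coordinates are independent with law $\sigma$. Thus $b_0$ is the right-hand side of the asserted inequality, and $b_n$ is the integrand on the left.

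Suppose that $c$ has been defined on $Y_1\cup\dots\cup Y_{l-1}$. If $h\in Q$ and $hy\in Y_l$, define $b^{h,s}(y)$ in the same way as $b_{l-1}(y)$, but with the coordinate $h$ set equal to $s\in\Sigma$ in addition. Then $\sum_s\sigma(s)b^{h,s}(y)=b_{l-1}(y)$. For $y\in Y_l$ let $c(y)$ be the first $s$, in a fixed ordering of $\Sigma$, that minimizes
\[
\Delta(y,s)=\sum_{h\in Q}\big(b^{h,s}(h^{-1}y)-b_{l-1}(h^{-1}y)\big).
\]
This choice is locally constant. The $\sigma$-average of $\Delta(y,\cdot)$ is zero, so $\Delta(y,c(y))\leq0$. Finally,
\[
b_l(y)-b_{l-1}(y)=\sum_{h\in Q,\ hy\in Y_l}\big(b^{h,c(hy)}(y)-b_{l-1}(y)\big),
\]
and invariance of $\mu$ gives $\int(b_l-b_{l-1})\,d\mu=\int_{Y_l}\Delta(y,c(y))\,d\mu(y)\leq0$.
\end{proof}

The order of the quantifiers in the next two propositions is important: in each, the set of labels is chosen before $R$.

\begin{proposition}\label{prop:random}
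Suppose that $G$ is not amenable. Let $d,N\in\N$ and $\delta>0$ satisfy $d^2/N\leq\delta/2$, and let $D\subseteq G$ be a finite symmetric set containing $e$. There is a finite set $T\subseteq G$ with the following property.

For every $R\in\N$ there are locally constant maps $c_1,\dots,c_d\colon Y\to T$ and a clopen set $B\subseteq Y$ such that $\mu(B)\leq\delta$ for all invariant measures $\mu$, and such that the following hold for every $y\in Y$, where $\ell_y(h,i)=c_i(hy)h$.
\begin{enumerate}
\item If $hy\notin B$, then for each $i$ at most $N$ pairs $(h',i')$ satisfy $\ell_y(h',i')=\ell_y(h,i)$.
\item Every non-empty set $P\subseteq G$ with $|P|\leq R$ and $Py\cap B=\emptyset$ contains an element $h$ for which at most one index $i$ has the property that $\ell_y(h',i')\in D\,\ell_y(h,i)$ for some $(h',i')\neq(h,i)$ with $h'\in P$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Kesten's theorem \cite{Kes} there are finitely supported probability measures $\nu$ on $G$ whose norm $\rho=\|\lambda(\nu)\|$ in the regular representation is arbitrarily small. Choose $\nu$ such that
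\[
\sum_{n\geq1}\big(d^2|D^2|\rho^2\big)^n\leq\delta/2,
\]
and let $T$ be its support.

Let $\omega_{h,i}$, for $h\in G$ and $1\le i\leq d$, be independent with law $\nu$, and put $\ell(h,i)=\omega_{h,i}h$. Call $h$ \emph{crowded} if, for some $i$, more than $N$ pairs $(h',i')$ satisfy $\ell(h',i')=\ell(h,i)$. Given $\omega_{e,i}$, the expected number of other pairs with $\ell(h',i')=\ell(e,i)$ is at most $d$. By Markov's inequality, $e$ is crowded with probability at most $d^2/N\leq\delta/2$.

A \emph{circuit} of length $n\geq1$ through $h_1$ consists of distinct elements $h_1,\dots,h_n$ and indices $i_s\neq j_s$ such that
\begin{equation}\label{eq:circuit}
\ell(h_{s+1},j_{s+1})\in D^2\,\ell(h_s,i_s),\qquad s\in\mathbb Z/n\mathbb Z.
\end{equation}
The $2n$ pairs that occur here are distinct, so the $n$ conditions are independent. Condition $s$ has probability $p(h_{s+1}h_s^{-1})$, where $p=\check\nu*1_{D^2}*\nu$ and $\check\nu(g)=\nu(g^{-1})$. The expected number of circuits of length $n$ through $e$ is therefore at most
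\[
d^{2n}\,p^{*n}(e)\leq d^{2n}\|\lambda(p)\|^n\leq\big(d^2|D^2|\rho^2\big)^n .
\]

Given $R$, let $b$ be the indicator function of the event that $e$ is crowded or lies on a circuit of length at most $R$. It depends on finitely many coordinates, and its expectation is at most $\delta$. Apply Lemma~\ref{lm:derandom} with $\Sigma=T^d$ and $\sigma=\nu^d$ to obtain $c=(c_1,\dots,c_d)$. Let $B$ be the set of those $y$ for which the configuration $\omega_{h,i}=c_i(hy)$ has $b=1$. By right translation, $hy\in B$ exactly when $h$ is crowded, or lies on a circuit of length at most $R$, in this configuration. This proves (i).

Suppose that (ii) fails for $P$. Call two distinct pairs in $P\times\{1,\dots,d\}$ \emph{close} if their values under $\ell=\ell_y$ differ by left multiplication with an element of $D$. Every $h\in P$ then has at least two indices $i$ such that $(h,i)$ is close to some pair.

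Start from such a pair $(h_1,i_1)$ and pass to a pair $(h_2,j_2)$ close to it. Choose $i_2\neq j_2$ such that $(h_2,i_2)$ is close to a pair $(h_3,j_3)$, and continue until a base is repeated. After discarding an initial segment, we may assume that $h_1,\dots,h_n$ are distinct and that $h_{n+1}=h_1$. Put $j_1=j_{n+1}$.

If $j_1\neq i_1$, this is a circuit. If $j_1=i_1$, then $n\geq2$ and
\[
\ell(h_2,j_2)\in D\,\ell(h_1,i_1)\subseteq D^2\,\ell(h_n,i_n),
\]
so $h_2,\dots,h_n$ form a circuit. Either case contradicts $Py\cap B=\emptyset$.
\end{proof}

The exceptional set $B$ will be dealt with by a second system of arrows. Given a finite family $a=(a_g)_{g\in F}$ of non-negative functions on $Y$ and a point $y\in Y$, let $\Gamma_y(a)$ be the bipartite graph on two copies of $G$ in which the left vertex $h$ is joined to the right vertex $gh$ when $a_g(hy)>0$.

\begin{proposition}\label{prop:small}
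Let $F_0\subseteq G$ be finite and non-empty. There are $\delta>0$ and a clopen set $W\subseteq Y$, whose translates $gW$, $g\in F_0$, are pairwise disjoint, with the following property.

If $B\subseteq Y$ is clopen and $\mu(B)\leq\delta$ for all invariant measures $\mu$, then there is a finite set $F\subseteq G$ such that, for every $R\in\N$, there are locally constant functions $a_g\geq0$, $g\in F$, for which
\begin{equation}\label{eq:marginals}
\sum_ga_g=5\cdot1_B,\qquad \sum_ga_g\circ g^{-1}\leq1_W,
\end{equation}
and no graph $\Gamma_y(a)$ has a cycle of length at most $2R$.
\end{proposition}

\begin{proof}
Put $E=F_0^{-1}F_0$. Take a clopen partition $Y_1,\dots,Y_n$ whose members have pairwise disjoint $F_0$-translates. Set $W_0=\emptyset$, $W_l=W_{l-1}\cup(Y_l\setminus EW_{l-1})$, and $W=W_n$. Then the $F_0$-translates of $W$ are pairwise disjoint, and $EW=Y$. Choose a clopen partition $(Z_s)_{s\in E}$ of $Y$ with $sZ_s\subseteq W$, and put $\delta=1/(6|E|)$.

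Given $B$, Lemma~\ref{lm:transport} provides functions $f_g$ with $\sum f_g=5\cdot1_B$ and $\sum f_g\circ g^{-1}<1/|E|$. We can make them locally constant by sampling them on a fine clopen partition that refines $\{B,Y\setminus B\}$. The functions
\[
a_g(y)=\sum_{s\in E}f_{s^{-1}g}(y)\,1_{Z_s}(s^{-1}gy)
\]
then satisfy \eqref{eq:marginals}. They vanish for $g$ outside a finite set $F$.

Now let $R$ be given. We remove short cycles without changing the two sums in \eqref{eq:marginals} and without creating edges. Write $(h,g)$ for the potential edge from $h$ to $gh$, where $g\in F$. Let $\gamma$ be a cycle of potential edges, of length at most $2R$, through the left vertex $e$. Give its edges alternating signs $\epsilon(h,g)=\pm1$, and put $\epsilon=0$ on all other edges. Let $H$ be the set of left vertices of $\gamma$, and let $U$ be a clopen set whose $H$-translates are pairwise disjoint. Put
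\[
\theta(y)=\min\{a_g(hy):\epsilon(h,g)=-1\}
\]
if $y\in U$ and $\gamma\subseteq\Gamma_y(a)$, and put $\theta(y)=0$ otherwise. Replace $a_g$ by
\[
a_g+\sum_{h\in H}\epsilon(h,g)\,\theta\circ h^{-1}.
\]
The new functions are locally constant and non-negative, and no edge has been created. The signs cancel at every vertex of $\gamma$, so both sums in \eqref{eq:marginals} are unchanged. For $y\in U$, the graph $\Gamma_y(a)$ no longer contains $\gamma$.

There are finitely many cycles $\gamma$ to consider, and for each of them finitely many such sets $U$ cover $Y$. Treat them one after another. This suffices, because a cycle in $\Gamma_y(a)$ through the left vertex $h$ is a right translate of a cycle in $\Gamma_{hy}(a)$ through $e$.
\end{proof}

\section{Actions with thin walls}

We first prove the main result under the weakest hypothesis that the argument allows.

\begin{definition}\label{def:walls}
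A $G$-space $X$ \emph{has thin walls} if there are a free zero-dimensional $G$-space $Y$ and a closed invariant set $J\subseteq X\times Y$ such that all fibres $J_x=\{y:(x,y)\in J\}$ are non-empty, and such that for every clopen set $U\subseteq Y$ the closed set
\[
\{x\in X: J_x\text{ meets both $U$ and $Y\setminus U$}\}
\]
is thin.
\end{definition}

If $Y$ is a factor of $X$, we can take $J$ to be the graph of the factor map, and the displayed sets are empty. In general, put $\widehat U=\{x:J_x\subseteq U\}$ for a clopen set $U\subseteq Y$. This set is open, $\widehat{gU}=g\widehat U$, and disjoint clopen sets give disjoint open sets.

\begin{theorem}\label{thm:main}
Let an exact group $G$ act minimally on $X$. Suppose that $X$ has thin walls and no invariant measure. Then $X\precsim V$ for every non-empty open set $V\subseteq X$. If the action is amenable, then $X\prec V$.
\end{theorem}

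\begin{proof}
Since there is no invariant measure, $G$ is not amenable and $X$ has no isolated points. Choose pairwise disjoint non-empty open sets $V_1,V_2,V_3\subseteq V$. We shall cover $X$ by three compact sets and compare them with $V_1$, $V_2$ and $V_3$.

\medskip\noindent\emph{The choices.} These are made in the following order.

\begin{enumerate}
\item Take a finite set $F_0$ with $X=\bigcup_{g\in F_0}g^{-1}V_2$. Let $W$ and $\delta$ be given by Proposition~\ref{prop:small}.

\item Let $k$ be given by Lemma~\ref{lm:slots} for $V_1$. Put $d=2k+3$ and take $N\geq2d^2/\delta$. Let the sets $U_{j,l,f}$, with $f$ in a finite set $F_1$, witness $N\cdot X\prec k\cdot V_1$. Choose $q_{j,l,f}\in C(X)_+$ supported in $U_{j,l,f}$, with $\sum_{l,f}q_{j,l,f}=1$ for each $j$. Put $q_{j,l,f}=0$ for $f\notin F_1$.

\item Let $T$ be given by Proposition~\ref{prop:random} for $d$, $N$, $\delta$ and $D=F_1^{-1}F_1$. Let $R_1$ be given by Proposition~\ref{prop:sparse} for the label set $F_1T$. Take $c_1,\dots,c_d$ and $B$ as in Proposition~\ref{prop:random} for $R_1$.

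\item Let $F_2$ be the finite set that Proposition~\ref{prop:small} gives for $B$. Let $R_2$ be given by Proposition~\ref{prop:sparse} for $F_2$. Take $(a_g)_{g\in F_2}$ as in Proposition~\ref{prop:small} for $R_2$.
\end{enumerate}

Fix a linear order on $\{1,\dots,d\}\times T$. For $y\in Y\setminus B$ and $i\leq d$, let $j_i(y)$ be the position of $(i,c_i(y))$ in the list of those pairs $(i',t)$ for which $c_{i'}(t^{-1}c_i(y)y)=t$. The function $j_i$ is locally constant, and $j_i\leq N$ by Proposition~\ref{prop:random}(i). By construction, for every $y\in Y$ the map
\begin{equation}\label{eq:slot}
(h,i)\longmapsto\big(\ell_y(h,i),\,j_i(hy)\big)\quad\text{is injective on }\{(h,i):hy\notin B\}.
\end{equation}
Let $b_{i,t,j}$ be the indicator function of $\{y\notin B:c_i(y)=t,\ j_i(y)=j\}$.

\medskip\noindent\emph{Passing from $Y$ to $X$.} Take a finite clopen partition $\mathcal Q$ of $Y$ on whose members all the functions $1_B$, $a_g$ and $b_{i,t,j}$ are constant. The complement of $\bigcup_{U\in\mathcal Q}\widehat U$ is thin. By Lemma~\ref{lm:basic} it has an open neighbourhood $O$ with
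\begin{equation}\label{eq:third}
\overline O\prec V_3 .
\end{equation}
Put $K=X\setminus O$. The sets $K\cap\widehat U$, $U\in\mathcal Q$, form a partition of $K$ into compact sets. Choose continuous functions $\chi_U\colon X\to[0,1]$, supported in $\widehat U$ and equal to $1$ on $K\cap\widehat U$.

For a function $a\geq0$ on $Y$ that is constant on each $U\in\mathcal Q$, put $\widetilde a=\sum_Ua(U)\chi_U$. Whenever $(x,y)\in J$ we have
\begin{equation}\label{eq:transfer}
\widetilde a(x)\leq a(y),\qquad x\in K\Rightarrow\widetilde a(x)=a(y),\qquad x\in\supp\widetilde a\Rightarrow a(y)>0.
\end{equation}
Write $K=K_1\cup K_2$, where $K_2=K\cap\widehat B$ and $K_1=K\setminus K_2$. Both sets are compact.

\medskip\noindent\emph{The set $K_1$.} For $i\leq d$ and $g\in F_1T$ define
\[
w_{i,g}(x)=\sum_{t\in T}\sum_{j\le N}\widetilde b_{i,t,j}(x)\sum_{l\le k}q_{j,l,gt^{-1}}(tx).
\]
We have $\sum_gw_{i,g}=\sum_{t,j}\widetilde b_{i,t,j}\leq1$, with equality on $K_1$. This is therefore a system of arrows, and $\sum_{i,g}w_{i,g}=2k+3$ on $K_1$.

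Fix $(x,y)\in J$. By \eqref{eq:transfer} and the invariance of $J$, an element $h'$ can belong to $\tau_x(h,i)$ only if $hy\notin B$ and
\begin{equation}\label{eq:target}
h'=f\,\ell_y(h,i),\qquad h'x\in fU_{j,l,f},\qquad j=j_i(hy),
\end{equation}
for some $f\in F_1$ and $l\leq k$. This has three consequences.

First, $g\cdot\supp w_{i,g}\subseteq V_1$.

Second, the system is $R_1$-sparse. Indeed, let $P\subseteq G$ be non-empty with $|P|\leq R_1$. If $hy\in B$ for some $h\in P$, then all arrows based at $h$ have empty target sets. Otherwise Proposition~\ref{prop:random}(ii) applies, since by \eqref{eq:target} the values of $\ell_y$ on two colliding arrows differ by left multiplication with an element of $D$.

Third, each $h'\in G$ lies in the target sets of at most $k$ arrows. For a given $l$, the point $h'x$ lies in at most one of the sets $fU_{j,l,f}$. Thus $h'$ and $l$ determine $j$ and $f$ in \eqref{eq:target}, and then they determine $(h,i)$ by \eqref{eq:slot}. The Cauchy--Schwarz inequality, applied at each $h'$, now gives
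\[
\Big\|\sum_i\pi_x(t_i)\xi_i\Big\|^2\leq k\sum_{h,i}|\xi_i(h)|^2\sum_gw_{i,g}(hx)\leq k\sum_i\|\xi_i\|^2
\]
for all $\xi_1,\dots,\xi_d\in\ell^2(G)$. Hence $\|\sum_it_it_i^*\|\leq k$.

Proposition~\ref{prop:sparse} shows that $K_1\precsim V_1$, and that $K_1\prec V_1$ if the action is amenable.

\medskip\noindent\emph{The set $K_2$.} Take the index set $I=F_2$, and put $w_{g,g}=\widetilde a_g$ and $w_{i,g}=0$ for $i\neq g$. By \eqref{eq:marginals} and \eqref{eq:transfer} this is a system of arrows, and
\[
\sum_{i,g}w_{i,g}=5\ \text{ on }K_2,\qquad \sum_it_it_i^*=\sum_g\widetilde a_g\circ g^{-1}\leq1,\qquad g\cdot\supp\widetilde a_g\subseteq\widehat W .
\]
If $(x,y)\in J$, then every arrow with a non-empty target set at $x$ is an edge of $\Gamma_y(a)$. Suppose that each element of a non-empty set $P$ were the base of two arrows colliding with arrows based in $P$. The colliding arrows would then form a finite subgraph of $\Gamma_y(a)$ with minimal degree at least two, and hence with a cycle of length at most $2|P|$. So the system is $R_2$-sparse.

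Choose an open set $W'$ that contains all the sets $g\cdot\supp\widetilde a_g$ and satisfies $\overline{W'}\subseteq\widehat W$. Proposition~\ref{prop:sparse}, with $1$ in place of $k$, gives $K_2\precsim W'$, and $K_2\prec W'$ in the amenable case. The open sets $\widehat W\cap g^{-1}V_2$, $g\in F_0$, cover $\overline{W'}$. Their translates by $g$ are subsets of $V_2$, and they are pairwise disjoint because the sets $gW$ are. Thus $\overline{W'}\prec V_2$. By Lemma~\ref{lm:basic} we get $K_2\precsim V_2$, and $K_2\prec V_2$ in the amenable case.

\medskip
Since $X=K_1\cup K_2\cup\overline O$, the theorem follows from \eqref{eq:third} and Lemma~\ref{lm:basic}(i).
\end{proof}

\section{Finite-dimensional factors}

We now show that a free finite-dimensional factor produces thin walls. In this section $X$ is infinite and the action is minimal.

\begin{lemma}\label{lm:thin}
Let $C\subseteq X$ be closed, and suppose that there is $n$ such that $|\{g\in G:gx\in C\}|\leq n$ for all $x\in X$. Then $C$ is thin.
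\end{lemma}

\begin{proof}
We use induction on $n$; for $n=0$ the set is empty. Let $V$ be open and non-empty, and choose disjoint non-empty open sets $V_1,V_2\subseteq V$. Take $g_1,\dots,g_m$ with $X=\bigcup_jg_j^{-1}V_1$, and put
\[
U_j=g_j^{-1}\Big(V_1\setminus\bigcup_{i<j}g_iC\Big),\qquad C'=C\setminus\bigcup_jU_j .
\]
Every orbit that meets $C$ also meets $C\setminus C'$. To see this, let $x\in C$ and choose $j_0$ such that $z=g_{j_0}x$ lies in $V_1$. If $j$ is the least index with $g_j^{-1}z\in C$, then $g_j^{-1}z\in C\cap U_j$.

The closed set $C'$ therefore satisfies the hypothesis with $n-1$, and it has an open neighbourhood $O$ with $\overline O\prec V_2$. The compact set $C\setminus O$ is a union of compact sets $K_j\subseteq C\cap U_j$. The sets $g_jK_j$ are pairwise disjoint compact subsets of $V_1$, so they have pairwise disjoint open neighbourhoods in $V_1$. Hence $C\setminus O\prec V_1$, and $C\prec V$.
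\end{proof}

\begin{lemma}\label{lm:walls}
Suppose that, for every $g\neq e$, the space $X$ is covered by finitely many open sets $U$ such that $g\overline U\cap\overline U=\emptyset$ and $\partial U$ is thin. Then $X$ has thin walls.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the countable family formed by these covers, one cover for each $g\ne e$. Let $G$ act on $\Omega=\{0,1\}^{\mathcal U\times G}$ by $(gy)(U,h)=y(U,hg)$. Let $J$ be the set of all $(x,y)\in X\times\Omega$ such that
\[
hx\in U\Rightarrow y(U,h)=1,\qquad hx\notin\overline U\Rightarrow y(U,h)=0,
\]
for all $U\in\mathcal U$ and $h\in G$. This set is closed and invariant, and its fibres are non-empty. Let $Y$ be its projection to $\Omega$.

Given $(x,y)\in J$ and $g\neq e$, choose $U\in\mathcal U$ with $x\in U$ and $g\overline U\cap\overline U=\emptyset$. Then $y(U,e)=1$ and $(gy)(U,e)=0$. So $G$ acts freely on $Y$.

A clopen subset of $Y$ depends on finitely many coordinates $(U,h)$, and each such coordinate is constant on $J_x$ unless $x\in h^{-1}\partial U$. The sets in Definition~\ref{def:walls} are thus closed subsets of finite unions of thin sets.
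\end{proof}

We use the following general position theorem of Szab\'o \cite[Theorem 3.8]{Sz}, which extends a result of Lindenstrauss \cite{Lin}.

\begin{quote}
Let a countably infinite group act freely on a compact metrizable space of covering dimension $n<\infty$. Then every point has arbitrarily small open neighbourhoods $U$ such that any $n+1$ translates of $\partial U$ by distinct group elements have empty intersection.
\end{quote}

\begin{theorem}\label{thm:dichotomy}
Let a countably infinite exact group $G$ act minimally on a compact Hausdorff space $X$. Suppose that there is an equivariant continuous surjection $p\colon X\to X_0$ onto a compact metrizable space of finite covering dimension on which $G$ acts freely.
\begin{enumerate}
\item If $X$ has an invariant measure, then $C(X)\rtimes_rG$ is simple and stably finite.
\item If $X$ has no invariant measure, then $C(X)\rtimes_rG$ is simple and purely infinite.
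\item If $X$ has no invariant measure and the action is amenable, then the action has dynamical comparison.
\end{enumerate}
\end{theorem}

\begin{proof}
The action on $X$ is free and minimal, so the crossed product is simple \cite{AS}. An invariant measure, composed with the canonical expectation, gives a tracial state, which is faithful by simplicity. This proves (i).

Let $g\neq e$. By Szab\'o's theorem, $X_0$ is covered by finitely many open sets $U_0$ such that $g\overline{U_0}\cap\overline{U_0}=\emptyset$, and such that for every point $z$ at most $\dim X_0$ group elements move $z$ into $\partial U_0$. The boundary of $p^{-1}(U_0)$ lies in $p^{-1}(\partial U_0)$, and is therefore thin by Lemma~\ref{lm:thin}. Lemma~\ref{lm:walls} shows that $X$ has thin walls. Now (ii) follows from Theorem~\ref{thm:main} and Lemma~\ref{lm:pi}, and (iii) follows from Theorem~\ref{thm:main}.
\end{proof}

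\section{Applications of the main results}

The first corollary answers Cuntz's question for the algebras considered here.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:dichotomy}, the non-zero projections in matrix algebras over $C(X)\rtimes_rG$ are either all finite or all infinite. This holds in particular for every free minimal action of a countably infinite exact group on a finite-dimensional compact metrizable space.
\end{corollary}

\begin{proof}
The two alternatives are (i) and (ii) of the theorem. For the last statement take $X_0=X$.
\end{proof}

The next corollary settles Problems XXXII(2) and XXXIII of \cite{STW} for those actions of non-amenable groups that have a free finite-dimensional factor.

\begin{corollary}\label{cor:kirchberg}
Let a countable non-amenable group $G$ act minimally and amenably on a compact metrizable space $X$, and suppose that the action has a free finite-dimensional metrizable factor. Then the action has dynamical comparison, and $C(X)\rtimes G$ is a unital Kirchberg algebra in the UCT class. In particular, it absorbs $\mathcal O_\infty$ and the Jiang--Su algebra.
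\end{corollary}

\begin{proof}
The group is exact because it has an amenable action. An amenable action of a non-amenable group has no invariant measure, so parts (ii) and (iii) of Theorem~\ref{thm:dichotomy} apply. The crossed product is nuclear \cite[Section 4.3]{BO} and satisfies the UCT \cite{Tu}. Kirchberg algebras absorb $\mathcal O_\infty$ \cite{KP}, and hence also the Jiang--Su algebra.
\end{proof}

Since the factor is allowed to preserve a measure, one fixed system is enough to make every action without invariant measures purely infinite.

\begin{corollary}\label{cor:product}
Let $G$ be exact, and let $X_0$ be a free, finite-dimensional, metrizable $G$-space. If $X$ is any $G$-space without invariant measures, and $M$ is a minimal non-empty closed invariant subset of $X\times X_0$, then $C(M)\rtimes_rG$ is simple and purely infinite.
\end{corollary}

\begin{proof}
An invariant measure on $M$ would project to one on $X$. The image of $M$ in $X_0$ is a free finite-dimensional factor of $M$.
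\end{proof}

For a residually finite group one can take $X_0$ to be a free odometer. For a countable subgroup of a compact Lie group one can take $X_0$ to be that Lie group, with the action by left translation.

We can also say exactly what remains to be proved for general amenable actions.

\begin{corollary}\label{cor:criterion}
Let a countable non-amenable group act freely, minimally and amenably on a compact Hausdorff space $X$. The following conditions are equivalent:
\begin{enumerate}
\item the action has dynamical comparison;
\item for every $g\neq e$, the space $X$ is covered by finitely many open sets $U$ such that $g\overline U\cap\overline U=\emptyset$ and $\partial U$ is thin;
\item $X$ has thin walls.
\end{enumerate}
\end{corollary}

\begin{proof}
If (i) holds, then every closed set is thin, and (ii) follows from freeness and compactness. Lemma~\ref{lm:walls} gives (ii) $\Rightarrow$ (iii), and Theorem~\ref{thm:main} gives (iii) $\Rightarrow$ (i).
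\end{proof}

\begin{remark}[The role of infinite dimension]
The finite projection in \cite{Ror} survives because infinitely many line bundles, placed on independent coordinates, have a non-vanishing joint Euler class. Theorem~\ref{thm:dichotomy} shows that independent coordinates alone cannot produce this effect in $C(X)\rtimes_rG$, once freeness is visible on a finite-dimensional factor. In the proof of Theorem~\ref{thm:main}, the functions $q_{j,l,f}$ may depend on the point of $X$ in an arbitrarily complicated way. We use only that their translates overlap at most $k$ times and that their labels lie in $F_1$.
\end{remark}

\begin{question}
Let a countable exact group act freely and minimally on a compact metrizable space $X$ without invariant measures. Must $C(X)\rtimes_rG$ be purely infinite? If the action is amenable, must it have thin walls?
\end{question}

By Theorem~\ref{thm:dichotomy}, a counterexample to either statement can have no free finite-dimensional metrizable factor.

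\end{document}
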